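\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CL}{\mathcal L}\newcommand{\CF}{\mathcal F}\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}\newcommand{\sT}{\mathsf T}
\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}\newcommand{\ff}{\mathfrak f}\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Sym}{Sym}
\newtheorem{thm}{Theorem}[section]\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
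\title{Lower bounds for $L$-invariants of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a $p$-adic isogeny estimate for totally degenerate abelian varieties
with real multiplication. If a single component of their $L$-invariants agrees
to a precision which is polynomial in the heights, the degree of the ground
field and the norm of the prime, then they are isogenous. We deduce lower
bounds for the Fontaine--Mazur $L$-invariants of Hilbert newforms of parallel
weight two, and their non-constancy in Hida families.
\end{abstract}

\section*{Introduction}

Let $f$ be a newform of weight $2$ whose level is exactly divisible by $p$,
with $a_p=1$. Its $p$-adic $L$-function has an exceptional zero at $s=1$.
Mazur, Tate and Teitelbaum \cite{MTT} predicted, and Greenberg and Stevens
\cite{GS} proved, that the derivative there is $\CL(f)$ times the algebraic
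part of $L(f,1)$.

Now let $f$ be a Hilbert newform over a totally real field $F$ which is
Steinberg at a prime $\fp$ above $p$. Its $L$-invariant is a vector
$(\CL_\tau(f))_\tau$, indexed by the embeddings $\tau:F_\fp\to\Qb_p$. There
are two basic questions about it:

(1) do its various definitions agree?

(2) is it non-zero, and how small can it be?

\noindent The first question is well understood. Chida, Mok and Park
\cite{CMP} conjectured that the Teitelbaum type and the Fontaine--Mazur
invariants are equal, and Xie \cite{Xie} proved this when $\fp$ is the only
prime above $p$. See \cite{GR,BGW} for later comparison theorems, and
\cite{Sp,BDJ} for the exceptional zero formula. That formula determines the
order of the zero only if one knows the following.

\begin{conj}[Greenberg \cite{Gr}]\label{conj}
The sum $\sum_\tau\CL_\tau(f)$ is non-zero.
\end{conj}

If $f$ comes from an elliptic curve, each $\CL_\tau(f)$ is non-zero, because
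Tate periods are transcendental \cite{BDGP}. If $f$ has parallel weight two
and a Hecke field of degree $g>1$, then $\CL_\tau(f)$ is a linear form, with
algebraic coefficients, in the logarithms of $g$ periods. These periods are
not known or expected to be algebraic. So neither \cite{BDGP} nor the theory of
linear forms in logarithms applies. In this paper we bound from below the
difference of two such forms.

Let $K$ be a totally real field of degree $g$ with ring of integers $O$. Let
$k\subset\Qb\subset\C_p$ be a number field and $v$ the induced place. An
abelian variety $A/k$ of dimension $g$, with an action of $O$ and split toric
reduction at $v$, has an $L$-invariant $\CL_\sigma(A)\in\C_p$ for each embedding
$\sigma:K\to\Qb$ (Section \ref{ss:periods}). We write $h(A)$ for the stable
Faltings height. We prove the following.

\begin{thm}\label{thm:main}
There is a constant $\kappa$, depending only on $K$, with the following
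property. Let $A_1,A_2$ be two abelian varieties over $k$ as above, and put
\[ H=\max\{[k:\Q],\ \mathrm Nv,\ h(A_1),\ h(A_2)\}. \]
If $A_1$ and $A_2$ are not $K$-linearly isogenous over $\Qb$, then for every
$\sigma$
\[ \ord_p\bigl(\CL_\sigma(A_1)-\CL_\sigma(A_2)\bigr)\le H^\kappa . \]
\end{thm}

For $g=1$ the non-vanishing of this difference is the point of Serre's isogeny
theorem for curves with non-integral $j$-invariant \cite{Se}. For any $g$,
rigid uniformization shows that the $g$ components together determine the
isogeny class. One component imposes only one transcendental equation on a
moduli space of dimension $g$. Some dependence on the heights is necessary, as
one sees from elliptic curves with invariants $j$ and $j+p^n$.

Theorem \ref{thm:main} gives a local counterpart of the isogeny estimates of
Masser and W\"ustholz \cite{MW}. It uses one decomposition group and one prime
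of $K$.

\begin{cor}\label{cor:torsion}
There is a constant $\kappa'$, depending only on $K$, with the following
property. Let $\lambda\mid p$ be a prime of $K$. If
$A_1[\lambda^m]\cong A_2[\lambda^m]$ as $O[G_{k_v}]$-modules for some
$m\ge H^{\kappa'}$, then $A_1$ and $A_2$ are $K$-linearly isogenous over $\Qb$.
\end{cor}

Let $f$ be a Hilbert newform of parallel weight two and trivial central
character, of level exactly divisible by $\fp$, with $U_\fp f=f$. Let $K$ be its
Hecke field, embedded by $\sigma$, and let $A_f$ be its abelian variety.
Comparing $\CL_\tau(f)$ with its own conjugates over $\Q_p$ we obtain

\begin{thm}\label{thm:hilbert}
Assume one of the following conditions:
\begin{enumerate}
\item[(a)] some conjugate of $A_f$ over the subfield $F\cap\Q_p$ of $F_\fp$ is
not isogenous to $A_f$ over $\Qb$;
\item[(b)] $\sigma(a_\fq(f))^2\notin\tau(F_\fp)$ for some prime $\fq\nmid p$ not
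dividing the level.
\end{enumerate}
Then $\CL_\tau(f)\neq0$. More precisely, for every $a\in\Q_p$,
\[ \ord_p(\CL_\tau(f)-a)\le\max\{p,\,h(A_f)\}^{\kappa''}, \]
where $\kappa''$ depends only on $K$ and $[F:\Q]$.
\end{thm}

If $\fp$ is the only prime above $p$, as in \cite{Xie}, then $F\cap\Q_p=\Q$. If
$\fp$ has degree one, the theorem gives Conjecture \ref{conj} under condition
(b). We also show that $\CL_\tau$ is non-constant on every Hida family which is
Steinberg at $\fp$ and whose weights vary at another prime above $p$ (Corollary
\ref{cor:hida}).

Here is an outline of the proof. On a Hilbert--Siegel modular variety, keeping
the $\sigma$-part of the periods constant defines an algebraic foliation. A
determinant estimate shows that a Galois stable set of points of small height
cannot lie very near a much smaller number of $p$-adic leaves. If
$\CL_\sigma(A_1)$ is very close to $\CL_\sigma(A_2)$, it is easy to put many
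varieties isogenous to a power of $A_1\times A_2$ near one leaf. The difficulty
is to do so for all their Galois conjugates at once. For this we let a Clifford
algebra act on an $\ell$-adic Tate module, and attach isogenies to isotropic
submodules of rank $4$. This family is Galois stable. In each of its members,
one of the four isotropic vectors acts through a definite quadratic space over
$K$, and moves the point only along the leaves, up to the given error. So the
points are counted by submodules of rank $4$, and the leaves by submodules of
rank $3$.

Several ingredients are classical. Transcendence proofs of isogeny theorems go
back to the Chudnovskys and to \cite{MW}. Algebraic foliations over number
fields are studied by Bost \cite{Bo} and Binyamini \cite{Bi}, and interpolation
determinants are due to Laurent \cite{Lau}. We pass from an inequality on curves
to interpolation in the usual way, through nefness \cite{Laz}. Interpolation
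along transcendental leaves is also the basis of recent work on logarithms by
OpenAI and the Chudnovskys; see \cite{CC}. Our lattices combine Kneser's
neighbours \cite{Kn} with the construction of Kuga and Satake \cite{KS}. At
primes of good ordinary reduction, a related qualitative result is the local
indecomposability theorem of Hida and Zhao \cite{Hi2,Zhao}.

We do not prove Conjecture \ref{conj} in full. Our method compares two abelian
varieties, and it cannot compare an abelian variety with the Kummer motive of
$p$. So it does not exclude the vanishing of a component which is forced by
symmetry to lie in $\Q_p$. Nor does it treat a sum of several components, or
higher weight at $\fp$.

The paper is organized in seven sections. In Section \ref{sec:L} we recall
$L$-invariants and normalize the periods. Section \ref{sec:interp} proves an
interpolation theorem for foliations. Section \ref{sec:moduli} introduces the
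modular varieties and their $p$-adic charts, and Section \ref{sec:det} contains
the determinant estimate. The Galois stable sets are constructed in Section
\ref{sec:cliff}. Theorem \ref{thm:main} is proved in Section \ref{sec:proof},
and Section \ref{sec:hilbert} treats Hilbert modular forms.

\section*{Notations}

We fix $\Qb\subset\C_p$ and write $\ord=\ord_p$, so that $\ord p=1$. The
logarithm is normalized by $\log p=0$. The letter $\iota$ runs through the
embeddings $K\to\Qb$, and $\Delta_K$ is the discriminant of $K$. Replacing $A_i$
by $A_i\otimes\Z[\sqrt2]$ when $K=\Q$, we assume in the proof of Theorem
\ref{thm:main} that $g\ge2$.

Let $k_0$ be the field generated by the conjugates of $K$ and the $12$th roots of
unity. Choose $\nu\in\{3,4\}$ prime to $p$. Of the two smallest primes $>3$ which
split completely in $K$, let $\ell$ be one different from $p$. Let $\fl$ be a
prime of $K$ above $\ell$, so that $O_\fl=\Z_\ell$.

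Outside Section \ref{sec:interp}, the letter $c$ denotes positive constants which
depend only on $K$ and may change from line to line.

\section{$L$-invariants of totally degenerate abelian varieties}\label{sec:L}

\subsection{Periods}\label{ss:periods}

We use rigid uniformization as in \cite{BL} and \cite[Chapters II, III]{FC}. Let
$A$ be as in the introduction. Then $A^{\rm an}=\Hom(X,\Gm)/\Lambda$, where $X$
and $\Lambda$ are invertible $O$-modules. The period pairing
$[\ ,\ ]:\Lambda\times X\to k_v^\times$ satisfies $[ay,x]=[y,ax]$ for $a\in O$,
and its valuation is non-degenerate. Hence there is a unique
$\CL(A)\in K\otimes_\Q\C_p$ such that, after extension of scalars to $\C_p$,
\[ \log[y,x]=\ord[\CL(A)y,x]. \]
We write $\CL_\iota(A)$ for its components. They are invariant under $K$-linear
isogenies. Since $\End^0(A_{\Qb})$ acts faithfully on $\Lambda\otimes\Q$, we have
\begin{equation}\label{eq:end}\End^0_K(A_{\Qb})=K.\end{equation}

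Let now $X$ be any projective $O$-module of finite rank. Let
$Q:X\times X\to\C_p^\times$ be symmetric and bimultiplicative, with
$Q(ax,y)=Q(x,ay)$ and with $\ord Q$ positive definite. Then
$A(Q)=\Hom(X,\Gm)/X$ is a principally polarized abelian variety, on which $O$
acts by symmetric endomorphisms. Homomorphisms $A(Q)\to A(Q')$ correspond to
pairs $u:X\to X'$, $u^*:X'\to X$ with
\begin{equation}\label{eq:hom}Q'(ux,x')=Q(x,u^*x').\end{equation}
An isomorphism respects the polarizations when $u^*=u^{-1}$. For a homomorphism
$q:O\to\C_p^\times$ we write $A(q)$ for the variety attached to $X=O$ and
$Q(x,y)=q(xy)$.

\subsection{Normalization}

\begin{lem}\label{lem:norm}
Let $A_1,A_2$ be non-isogenous as in Theorem \ref{thm:main}. There are
homomorphisms $q_1,q_2:O\to\C_p^\times$ and a number field $k'\supset k_0$ of
degree at most $H^c$ such that:
\begin{enumerate}
\item[(a)] $A(q_i)$ is $K$-linearly isogenous to $A_i$ and has height at most
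$cH$. It is defined over $k'$, together with its polarization, its $O$-action and
its $\nu$-torsion points.
\item[(b)] $q_2(x)=q_1(x)\exp\bigl(\sum_\iota\eta_\iota\,\iota(x)\bigr)$, where
$\ord\eta_\iota\ge3$ and the $\eta_\iota$ are not all zero.
\item[(c)] $\ord(\CL_\sigma(A_1)-\CL_\sigma(A_2))\le\ord\eta_\sigma+H$.
\end{enumerate}
\end{lem}

\begin{proof}
A variety related to $A_i$ by an isogeny of degree $m$ is a quotient of $A_i$ by a
subgroup of $A_i[m]$. So it is defined over an extension of $k$ of degree at most
$m^{4g^2}$, and its height is at most $h(A_i)+g\log m$. Its endomorphisms,
polarizations and $\nu$-torsion are defined over a further extension of bounded
degree. For (a) it therefore suffices to use isogenies of degree at most $H^c$.

Let $e_v\le H$ be the ramification index of $k_v$. Choose $y_i\in\Lambda_i$ and
$x_i\in X_i$ generating submodules of bounded index. Put $q_i^0(a)=[ay_i,x_i]$,
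and define $\delta_i$ by $e_v\ord q_i^0(a)=\Tr(\delta_ia)$. Then
$\Delta_K\delta_i\in O$. Multiplying $y_i$ by one of finitely many elements of
$O$, we may assume that $\delta_i$ is totally positive. The variety $A(q_i^0)$ is
related to $A_i$ by an isogeny of bounded degree. We claim that
\begin{equation}\label{eq:delta}\mathrm N_{K/\Q}(\delta_i)\le H^c.\end{equation}

Fix finitely many Siegel cusp forms of genus $g$, of a common weight and with
integral coefficients, having no common zero. One of them is non-zero at
$A(q_i^0)$. It is integral at all finite places and has bounded Petersson norm.
By the definition of the Faltings height, its valuation at our place is at most
$H^c$. Let $S$ be the Gram matrix of $\ord q_i^0(xy)$. The Fourier expansion shows
that the same valuation is at least the minimum of $\Tr(S'S)$ over positive
definite half-integral matrices $S'$. This minimum is at least
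$\frac g2(\det S)^{1/g}$, and $\det S=e_v^{-g}\Delta_K\mathrm N(\delta_i)$. This
proves (\ref{eq:delta}).

There is an integer $m\le(\mathrm Nv-1)p^3e_v$ such that the $m$th power of each
unit of $k_v$ is congruent to $1$ modulo $p^3$. Put
\[ q_1(x)=q_1^0(m\Delta_K^2\delta_2x),\qquad q_2(x)=q_2^0(m\Delta_K^2\delta_1x). \]
Then (a) holds. Both have valuation $e_v^{-1}\Tr(\delta x)$, where
$\delta=m\Delta_K^2\delta_1\delta_2\in O$. Their quotient is the $\Delta_K$th
power of a homomorphism with values in $1+p^3\CO_{\C_p}$. So it has the form given
in (b), and
\[ \eta_\iota=e_v^{-1}\iota(\delta)\bigl(\CL_\iota(A_2)-\CL_\iota(A_1)\bigr). \]
This gives (c). If all $\eta_\iota$ were zero, we would have $A(q_1)=A(q_2)$.
\end{proof}

\section{Interpolation along the leaves of a foliation}\label{sec:interp}

Let $U\subset\mathbb A^r$ be a smooth closed subvariety over $\Qb$, and let $\CF$
be an integrable subbundle of rank $d$ of its tangent bundle. In this section the
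constants $c$ depend only on $U$ and $\CF$.

For $x\in U$ let $\ff_x\subset\widehat\CO_{\mathbb A^r,x}$ be the ideal of the
formal leaf through $x$. Put $\fa_{x,T}=\ff_x+\fm_x^T$. This ideal has colength
$\binom{T+d-1}{d}$, and we also regard it as an ideal sheaf on $\mathbb P^r$. We
call $x$ {\it free} if no irreducible algebraic curve in $U$ through $x$ is
generically tangent to $\CF$. A {\it branch} of a curve at $x$ is a point of its
normalization above $x$.

\begin{lem}\label{lem:branch}
Let $x$ be free, and let $\beta$ be a branch at $x$ of an irreducible curve
$C\subset\mathbb A^r$. Then $\ord_\beta\ff_x\le c(\deg C)^2$.
\end{lem}

\begin{proof}
If $C\not\subset U$, apply B\'ezout's theorem to an equation of $U$. Suppose that
$C\subset U$. Fix finitely many polynomial $1$-forms whose common kernel on $U$ is
$\CF$. One of them, $\xi$, is non-zero on $C$. On the complete normalization of
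$C$ it has at most $c\deg C$ poles, and the genus is at most $(\deg C)^2$. So
$\ord_\beta\xi\le c(\deg C)^2$. As $\xi$ restricts to zero on the formal leaf, it
lies in $\ff_x\widehat\Omega^1+\widehat\CO\,d\ff_x$. Hence
$\ord_\beta\xi\ge\ord_\beta\ff_x-1$.
\end{proof}

\begin{lem}\label{lem:poly}
Let $x$ be free. Let $Z\subset\mathbb A^r$ be an irreducible subvariety through
$x$, of dimension $e\ge1$ and degree $\delta$. If $0<\epsilon\le1$ and
$T\ge c\,\delta^3\epsilon^{-r}$, there is a polynomial of degree at most
$\epsilon T$ which does not vanish identically on $Z$ and whose image in
$\widehat\CO_{Z,x}$ lies in $\fa_{x,T}\widehat\CO_{Z,x}$.
\end{lem}

\begin{proof}
Choose a finite affine linear projection $\pi:Z\to\mathbb A^e$ with $\pi(x)=0$.
Then $\widehat\CO_{Z,x}$ is finite and torsion free over
$R=\Qb[[u_1,\dots,u_e]]$. Choose a line through $0$ over whose generic point $\pi$
is \'etale. Its preimage is a curve of degree at most $\delta$, with at most
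$\delta$ branches at $x$. Choose $y\in\ff_x$ with
$\ord_\beta y=\ord_\beta\ff_x$ for all these branches.

Let $G$ be the norm of $y$ from $\widehat\CO_{Z,x}\otimes_R\mathrm{Frac}\,R$ to
$\mathrm{Frac}\,R$. Since $R$ is normal, the characteristic polynomial of $y$ has
coefficients in $R$. So $G\in R$, and $G\in y\widehat\CO_{Z,x}$ by the
Cayley--Hamilton theorem. By the \'etaleness, the norm commutes with restriction to
the line. There $G$ has order $\sum_\beta\ord_\beta y\le c\delta^3$, by Lemma
\ref{lem:branch}. Therefore
\[ \dim R/(G,\fm_R^T)\le c\,\delta^3T^{e-1}. \]
The polynomials in $u$ of degree at most $\epsilon T$ form a space of dimension at
least $(\epsilon T)^e/e!$. So a non-zero one lies in $(G,\fm_R^T)$, and we compose
it with $\pi$.
\end{proof}

\begin{lem}\label{lem:curve}
Let $x$ be free, $0<\epsilon\le1$ and $T\ge(2/\epsilon)^c$. For every irreducible
curve $C$ through $x$ we have
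$\sum_\beta\ord_\beta\fa_{x,T}\le\epsilon T\deg C$, where $\beta$ runs through the
branches of $C$ at $x$.
\end{lem}

\begin{proof}
The quantity
$T^{-1}\ord_\beta\fa_{x,T}=\min(T^{-1}\ord_\beta\ff_x,\ \ord_\beta\fm_x)$ does not
increase with $T$. So if the inequality fails for $T$, it fails for all $T'\le T$.
Assume this. We construct irreducible varieties $Z_i\supset C$ of dimension $r-i$
and degree at most $(2/\epsilon)^{c_i}$, starting with $Z_0=\mathbb A^r$.

Apply Lemma \ref{lem:poly} to $Z_i$ with the least permitted integer $T'$. This
integer is bounded by a fixed power of $2/\epsilon$, so $T'\le T$ if $c$ is large.
The resulting polynomial has more than $\epsilon T'\deg C$ zeros on $C$, so it
vanishes on $C$. Let $Z_{i+1}$ be a component, containing $C$, of its zero locus on
$Z_i$. Then $\deg Z_{i+1}\le T'\deg Z_i$. After $r$ steps $C$ is contained in a
point, which is absurd.
\end{proof}

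\begin{prop}\label{prop:interp}
Let $\Sigma$ be a set of $s$ free points, and let $T\ge(2s)^c$. Then the
polynomials of degree at most $rT$ surject onto
$\bigoplus_{x\in\Sigma}\CO/\fa_{x,T}$.
\end{prop}

\begin{proof}
Put $\fa=\bigcap_x\fa_{x,T}$. Let $\pi:\widetilde{\mathbb P}\to\mathbb P^r$ be a log
resolution of $\fa$ which is an isomorphism outside $\Sigma$. Write
$\fa\CO_{\widetilde{\mathbb P}}=\CO(-E)$, and let $E_0$ be the pull-back of a
hyperplane. The divisor $TE_0-E$ is nef. Indeed, on a contracted curve $\CO(-E)$ is
globally generated, and for the other curves we use Lemma \ref{lem:curve} with
$\epsilon=1/s$. So $(rT+r+1)E_0-rE$ is nef and big. The Kawamata--Viehweg theorem
now gives
\[ H^1(\mathbb P^r,\CO(rT)\otimes\mathcal J)=0,\qquad
\mathcal J=\pi_*\CO(K_{\widetilde{\mathbb P}/\mathbb P^r}-rE). \]
Here $\mathcal J$ is the multiplier ideal of $\fa^r$. Skoda's theorem
\cite[Theorem 9.6.21]{Laz} says that $\mathcal J\subset\fa$. As $\CO/\mathcal J$ has
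finite support, the proposition follows.
\end{proof}

\section{Hilbert--Siegel modular varieties}\label{sec:moduli}

\subsection{The foliation}

Put $n=2^{13}$. Let $Y/k_0$ be the moduli space of principally polarized abelian
varieties of dimension $ng$, with an action of $O$ by symmetric endomorphisms and a
symplectic level $\nu$ structure. It is smooth, and finite over the Siegel modular
variety. Let $\omega=\bigoplus_\iota\omega_\iota$ be the bundle of invariant
differentials. The Kodaira--Spencer map identifies the tangent bundle of $Y$ with
$\bigoplus_\iota(\Sym^2\omega_\iota)^\vee$. Put
\[ \CF=\bigoplus_{\iota\neq\sigma}(\Sym^2\omega_\iota)^\vee,\qquad
d=\operatorname{rank}\CF\ge1. \]
Over $\C$ each component of $Y$ is a quotient of a product of $g$ Siegel half
spaces, and $\CF$ is tangent to the fibres of the projection to the $\sigma$-factor.
In particular $\CF$ is integrable.

\begin{lem}\label{lem:free}
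Let $x\in Y(\Qb)$ correspond to a variety $K$-linearly isogenous to a power of
$A_1\times A_2$. Then no algebraic curve through $x$ is generically tangent to $\CF$.
\end{lem}

\begin{proof}
We work over $\C$ and put $H_i=H_1(A_i,\Q)$. Let $S\subset\Hom_K(H_i,H_j)$ be a
$K$-stable sub-Hodge structure whose $\sigma$-component $S_\sigma$ has type $(0,0)$.
We first show that $S$ has type $(0,0)$.

The space $S_\sigma$ consists of complex linear maps between two complex lines, so
$\dim_KS\le2$. If $\dim_KS=1$, each real component has rank one and weight zero, and
we are done. Suppose that $\dim_KS=2$. Let $*$ be the adjoint for $K$-linear
polarizations. The products $u^*u'$ with $u,u'\in S$ span a sub-Hodge structure of
$\End_K(H_i)$ whose $\sigma$-component is $\C$. Its trace zero part has dimension
one over $K$, so it has type $(0,0)$. This contradicts (\ref{eq:end}).

Now let $C$ be the normalization of a curve as in the statement. Let $\mathcal B$ be
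the $K$-algebra generated by the monodromy of $C$, acting on the homology of the
fibre at a point above $x$. By the semisimplicity of monodromy and the theorem of the
fixed part \cite[\S4]{De}, $\mathcal B$ is the commutant of a sub-Hodge structure. So
it is a sub-Hodge structure of a sum of copies of the $\Hom_K(H_i,H_j)$. The complex
structure on the $\sigma$-component is flat along $C$. Hence $\mathcal B_\sigma$ has
type $(0,0)$, and by the first step so does $\mathcal B$. Thus the monodromy preserves
a polarized integral Hodge structure, and is finite. The period map of a finite cover
of $C$ then lifts to a bounded domain, and is constant. This is a contradiction.
\end{proof}

\subsection{Coordinates and metrics}\label{ss:coord}

We use the minimal and toroidal compactifications of \cite[Chapters IV, V]{FC}. The
bundle $\det\omega$ is ample on the normalization $Y^*$ of the minimal
compactification in $Y$. So $Y$ is covered by finitely many open sets $U$ over $k_0$
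of the following kind.

$\bullet$ There are sections $X_0,\dots,X_r$ of a power of $\det\omega$ which embed
$Y^*$ in $\mathbb P^r$, and $U=\{X_0\ne0\}\subset\mathbb A^r$.

$\bullet$ There are functions $t_1,\dots,t_d$ on $U$ whose differentials form a basis
of $\CF^\vee$.

\noindent We fix such a covering. The basis $\partial_1,\dots,\partial_d$ of $\CF$
dual to the $dt_i$ consists of commuting derivations. After scaling the $t_i$, these
are induced by vector fields on $\mathbb A^r$ with coefficients in
$\CO_{k_0}[x_1,\dots,x_r]$. For $x\in U$ and a place $w$ put
$\|x\|_w=\max(1,|x_1|_w,\dots,|x_r|_w)$, and let $h(x)$ be the corresponding absolute
height. If $x$ corresponds to $B$, Faltings' comparison of heights gives
\begin{equation}\label{eq:height}h(x)\le c\max(1,h(B)).\end{equation}

Give $\omega$ the $p$-adic norm defined by semi-abelian models. After multiplying all
$X_i$ by a fixed integer we have, on $Y(\C_p)$ and $U(\C_p)$ respectively,
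\begin{equation}\label{eq:metric}
c^{-1}\le\max_i\|X_i\|\le1,\qquad \|\partial_j(x)\|\le c\|x\|^c .
\end{equation}
To see this, choose a normal compactification of $U$ which maps both to $Y^*$ and to a
toroidal compactification of the Siegel variety. The latter is proper over
$\Z[1/\nu,\zeta_\nu]$, and the norm comes from the extension of $\omega$ to it. On our
compactification the $X_i$ have no common zero, and $X_0^a\partial_j$ is regular for
some $a$. This gives the bounds. The data spread out over an open part of
$\operatorname{Spec}\CO_{k_0}$, so $c$ can be taken independent of the place.

\subsection{$p$-adic charts}

Let $A(Q)$, with a level structure, be a point of $Y(\C_p)$, and let $X$ be its
lattice. Consider tuples $z=(z_\iota)$, where $z_\iota$ is a symmetric bilinear form on
$X\otimes_{O,\iota}\C_p$. Let $\ord z_\iota$ be the least valuation of its values on
$X$. On the closed polydisc $\mathbb D=\{\ord z_\iota\ge2\text{ for all }\iota\}$ we have
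the family
\[ A(Qe^z),\qquad (Qe^z)(x,y)=Q(x,y)\exp\Bigl(\sum_\iota z_\iota(x,y)\Bigr). \]
Its $m$-torsion is constant for $m$ prime to $p$. Indeed, a torsion point of $A(Q)$
represented by $t$ with $t^m=Q(x,\cdot)$ extends to
$t\exp(m^{-1}\sum_\iota z_\iota(x,\cdot))$. We use this to identify the Tate modules
away from $p$, and the level structures, of all fibres. We obtain an analytic map
$\phi:\mathbb D\to Y^{\rm an}$, which we call a {\it chart}.

On $\mathbb D$ we have $\omega=X\otimes_\Z\CO$, and a $\Z$-basis of $X$ is orthonormal.
Up to sign, the Kodaira--Spencer map sends $x\cdot y$ to $d\log(Qe^z)(x,y)$
\cite[III.9]{FC}. So $\phi$ is \'etale, and it maps the slices $z_\sigma=\text{constant}$
to leaves of $\CF$.

The map $\phi$ is injective. For if $\phi(z)=\phi(z')$, the isomorphism is given by an
automorphism of $X$ which preserves $\ord Q$ and is trivial modulo $\nu$. It is the
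identity by Minkowski's lemma, and so $z=z'$.

We say that $\phi$ {\it covers $x$ to depth $\Xi$} if $x=\phi(z)$, where
$\ord z_\iota\ge3$ for all $\iota$ and $\ord z_\sigma\ge\Xi$. We allow $\Xi=\infty$.

Let $B$ be a point of $Y$ and $\CM$ a self-dual lattice in $V_\fl B$. Replacing
$T_\fl B$ by $\CM$ gives a point $B_\CM$ of $Y$. It is related to $B$ by an $O$-linear
$\ell$-power quasi-isogeny which respects the polarizations and level structures. Write
$A(Q)_\CM=A(Q_\CM)$, and use this quasi-isogeny to identify the two lattices after
inverting $\ell$. Then
\begin{equation}\label{eq:transport}A(Qe^z)_\CM=A(Q_\CM e^z).\end{equation}
Indeed, by (\ref{eq:hom}) the quasi-isogeny extends over $\mathbb D$, and its effect on
Tate modules is constant.

\section{A determinant estimate}\label{sec:det}

\begin{prop}\label{prop:det}
There is a constant $c_0$, depending only on $K$, with the following property. Let
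$k'\supset k_0$ have degree $D$, and let $U$ be one of the open sets of Section
\ref{ss:coord}. Let $\Sigma\subset U(\Qb)$ be a $G_{k'}$-stable set of $s\ge1$ free
points of height at most $h$, where $h\ge1$. Put $R=c_0D(h+\log s)$. If $\Sigma$ is
covered to depth $\Xi$ by $b$ charts, and $s\ge bR^d$, then
\[ \Xi\le R\,(2s)^{c_0}. \]
\end{prop}

\begin{proof}
Let $T\ge 2s$ be the least integer permitted in Proposition \ref{prop:interp}. Put
$L=rT$, $M_0=\binom{T+d-1}d$ and $M=sM_0$. By that proposition there are $M$ monomials
$G$ of degree at most $L$ such that
\[ \Delta=\det\bigl(\partial^\alpha G(x)\bigr)_{(x,\alpha),\,G}\neq0, \]
where $x\in\Sigma$ and $|\alpha|<T$. The group $G_{k'}$ permutes the rows, so
$\Delta^2\in k'$.

The function $\partial^\alpha G$ is given by a polynomial over $\CO_{k_0}$ of degree at
most $cT$. At each infinite place the sum of the absolute values of its coefficients is
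at most $(cT)^T$. Hence for each place $w$ of $k'$, extended to $\Qb$,
\begin{equation}\label{eq:trivial}
\log|\Delta|_w\le cTM_0\sum_{x\in\Sigma}\log\|x\|_w+
\begin{cases}cMT\log T&\text{if }w\mid\infty,\\0&\text{otherwise.}\end{cases}
\end{equation}

We improve this at the place $w_0$ given by $k'\subset\C_p$. Assign to each $x$ one of the
$b$ charts which covers it. On a chart, divide the matrix entries of $z$ by $p^2$. This
gives coordinates $(z',z'')$ on the unit polydisc, where $z''$ comes from $z_\sigma$ and
$z'$ has $d$ entries. The point $x$ has coordinates with $\ord z'_x\ge1$ and
$\ord z''_x\ge\Xi-2$.

Let $\phi_i$ be the function obtained from $X_i$ by trivializing $\det\omega$ with a basis
of $X$. By (\ref{eq:metric}), $\phi_i$ is a power series with integral coefficients. The same
holds for $\widetilde G=\phi_0^L\cdot(G\circ\phi)$, which is a monomial in the $\phi_i$. Let
$\Delta'$ be the determinant whose entry at $((x,\alpha),G)$ is the coefficient of
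$(z'-z'_x)^\alpha$ in $\widetilde G(z',z''_x)$.

The numbers $\partial^\alpha G(x)/\alpha!$ are the Taylor coefficients of $G$ on the same leaf,
in the coordinates $t$. They are obtained from the entries of $\Delta'$ by a block triangular
matrix. Its diagonal blocks are $\phi_0(z_x)^{-L}\Sym^j(\partial z'/\partial t)$ for $j<T$. By
(\ref{eq:metric}) their entries have absolute value at most $(p\|x\|)^{cT}$. So
\begin{equation}\label{eq:compare}
\log|\Delta|_{w_0}\le\log|\Delta'|+cTM_0\sum_{x\in\Sigma}\log\|x\|_{w_0}+cMT\log p .
\end{equation}

Now apply the product formula, with the weights $[k'_w:\Q_w]/D$. Use (\ref{eq:compare}) at
$w_0$ and (\ref{eq:trivial}) elsewhere. Since $\Sigma$ is Galois stable, the weighted sum of
$\sum_x\log\|x\|_w$ over all $w$ equals $\sum_xh(x)\le sh$. The weight of $w_0$ is at least
$1/D$, and $\log T\le c(1+\log s)$. We get
\begin{equation}\label{eq:liouville}
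\ord\Delta'\le c_1MT\,D(h+\log s)
\end{equation}
for a constant $c_1\ge1$.

Let $V$ be the least integer greater than $2c_1TD(h+\log s)$, and suppose that $\Xi\ge V+2$.
Write $\widetilde G(z',0)=\sum_\beta\widetilde G_\beta z'^\beta$. Modulo $p^V$ the entry of
$\Delta'$ at $((x,\alpha),G)$ equals
\[ \sum_{|\beta|<T+V}\binom\beta\alpha(z'_x)^{\beta-\alpha}\,\widetilde G_\beta . \]So, modulo $p^V$, all rows assigned to one chart are integral combinations of at most $(2V)^d$
integral vectors. If $c_0$ is large, then $s\ge bR^d$ implies
\[ b(2V)^d\le\frac{sT^d}{2\,d!}\le\frac M2 . \]
Thus the matrix of $\Delta'$ is congruent modulo $p^V$ to an integral matrix of rank at most
$M/2$. This gives $\ord\Delta'\ge MV/2$, contrary to (\ref{eq:liouville}). Therefore $\Xi<V+2$,
and the proposition follows.
\end{proof}

\section{Clifford lattices and Galois stable sets}\label{sec:cliff}

\subsection{Lattices attached to isotropic submodules}\label{ss:isotropic}

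Fix a power $\varpi>1$ of $\ell$ and put $N=\varpi^2$. Let $\CM$ be a self-dual symplectic
$\Z_\ell$-lattice. Let $W\subset\End(\CM)$ be a submodule of self-adjoint operators such that
$w^2$ is a scalar for every $w\in W$. Assume that the quadratic form $w\mapsto w^2$ is
unimodular. For a totally isotropic direct summand $I\subset W$ of rank $j$ put
\begin{equation}\label{eq:MI}
\CM(I)=\sum_{i=0}^j\varpi^{\,j-2i}I^i\CM ,
\end{equation}
where $I^i$ is spanned by the products of $i$ elements of $I$.

Choose a basis $w_1,\dots,w_j$ of $I$. Choose $w'_1,\dots,w'_j\in W$ spanning a totally
isotropic submodule, with $w_aw'_b+w'_bw_a=\delta_{ab}$. The $\pi_a=w_aw'_a$ are commuting
idempotents. We have $\pi_a\CM=w_a\CM$, and the adjoint of $\pi_a$ is $1-\pi_a$. Put
\[ \mu_a=\varpi^{-1}\pi_a+\varpi(1-\pi_a),\qquad \mu=\mu_1\cdots\mu_j . \]
The $\mu_a$ are symplectic, and come from $\mathrm{Spin}(W)(\Q_\ell)$. Conjugation by $\mu_a$
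multiplies $w_a$ by $N^{-1}$ and $w'_a$ by $N$, and fixes the vectors orthogonal to both. The
module $I^i\CM$ is the sum of the joint eigenspaces on which at least $i$ of the $\pi_a$ equal
$1$. Hence
\[ \CM(I)=\mu\CM . \]
In particular $\CM(I)$ is self-dual.

\begin{lem}\label{lem:MI}
\begin{enumerate}
\item[(a)] The lattice $\CM(I)$ determines $I$ modulo $N$.
\item[(b)] If $W$ has rank $15$, the number of lattices $\CM(I)$ with $I$ of rank $3$ is at most
$cN^{33}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that $w\in W\otimes\Q_\ell$ preserves $\CM$. Then $ww'+w'w\in\Z_\ell$ for all
$w'\in W$, and so $w\in W$. It follows that the vectors preserving $\CM(I)$ form the lattice
$\mu W\mu^{-1}$. Finally $N\mu W\mu^{-1}+NW=I+NW$.

(b) Let $\mathbf K$ be the principal congruence subgroup of level $\ell$ in
$\mathrm{Spin}(W)(\Z_\ell)$. It preserves $\CM$, and $\gamma\CM(I)=\CM(\gamma I\gamma^{-1})$ for
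$\gamma\in\mathbf K$. Its orbits on the compact set of all $I$ are open, so they are finite in
number. The orbit of $\mu\CM$ has at most $[\mathbf K:\mathbf K\cap\mu\mathbf K\mu^{-1}]$
elements. On the Lie algebra $\bigwedge^2W$, the eigenvalues of $\mu$ of positive valuation are
$N$, with multiplicity $3\cdot9$, and $N^2$, with multiplicity $3$. By the Iwahori decomposition
of $\mathbf K$ the index is $N^{33}$.
\end{proof}

\subsection{A Galois stable family}

From now on $q_1,q_2,\eta_\iota,k'$ are as in Lemma \ref{lem:norm}. The identification of Tate
modules along a disc, described in Section \ref{sec:moduli}, gives
\[ \sT:=T_\fl A(q_1)=T_\fl A(q_2). \]
This is a symplectic $\Z_\ell$-module of rank $2$. The identification respects the Weil pairings.
We make no claim that it respects the actions of $G_{k'}$.

Let $\Gamma_0,\dots,\Gamma_{11}$ be the matrices of left multiplication by the standard generators
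on the Clifford algebra of the sum of twelve squares over $\Z$. They are anticommuting symmetric
involutions of size $n/2$. Give $P_0=O^2\otimes\Z^{n/2}=O^n$ its standard form $\langle\ ,\ \rangle$,
and consider the operators
\[ e_0=\begin{pmatrix}0&1\\1&0\end{pmatrix}\otimes\Gamma_0,\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}\otimes\Gamma_0,\qquad
e_i=1\otimes\Gamma_i\quad(1\le i\le11). \]
They anticommute in pairs. The operator $\Pi=(1-e_0J)/2$ is the projection to the second half of
$P_0$. Put $E_0=\bigoplus_{i=0}^{11}Oe_i$. With the form $w\mapsto w^2$ this is a totally positive
unimodular $O$-lattice.

Put $Q_0(x,y)=q_1(\langle x,y\rangle)$ and $z_{0,\iota}(x,y)=\eta_\iota\,\iota\langle\Pi x,y\rangle$.
Then
\[ A(Q_0)=A(q_1)\otimes_OP_0,\qquad B:=A(Q_0e^{z_0})=A(q_1)^{n/2}\times A(q_2)^{n/2}. \]
Choose a level structure, so that $B\in Y(k')$. We have $T_\fl B=\CM_0:=\sT\otimes_OP_0$. For
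$a\in\End(\sT)$, with adjugate $a^*$, define an operator on $\CM_0$ by
\[ [a]=\begin{pmatrix}0&a^*\\a&0\end{pmatrix}\otimes\Gamma_0 . \]
It is self-adjoint, and $[a]^2=\det a$. Moreover $[1]=e_0$, and $[a]=a\otimes J$ when $a$ has trace
zero. So the module
\[ W=[\End(\sT)]\oplus\bigoplus_{i=1}^{11}\Z_\ell e_i
=(E_0\otimes_O\Z_\ell)\oplus(\mathfrak{sl}(\sT)\otimes J) \]
has rank $15$ and satisfies the assumptions of Section \ref{ss:isotropic}.

Let $\Theta$ be the set of linear maps $\theta:\End(\sT)\to\bigoplus_{i=1}^{11}\Z_\ell e_i$ such that
$\theta(a)^2=-\det a$. It is the set of $\Z_\ell$-points of a smooth scheme of relative dimension
$44-10=34$. It is not empty, since over $\Z_\ell$ a unimodular form represents every unimodular form of
smaller rank. Give $\Theta$ the probability measure whose image modulo each power of $\ell$ is uniform.
Each class modulo $N$ has measure at most $cN^{-34}$.

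For $\theta\in\Theta$ put
\[ I_\theta=\{[a]+\theta(a):a\in\End(\sT)\},\qquad \CM_\theta=\CM_0(I_\theta),\qquad
x(\theta)=B_{\CM_\theta}\in Y(\Qb). \]
The module $I_\theta$ is a totally isotropic direct summand of rank $4$. By Lemma \ref{lem:MI}(a),
$\CM_\theta$ determines $\theta$ modulo $N$. We have $N^2\CM_0\subset\CM_\theta\subset N^{-2}\CM_0$. So
there are at most $N^c$ points $x(\theta)$, and their Faltings heights are at most $c(H+\log N)$. They
are free by Lemma \ref{lem:free}. Let $m(x)$ denote the measure of $\{\theta:x(\theta)=x\}$.

\begin{lem}\label{lem:galois}
The function $m$ is invariant under $G_{k'}$.
\end{lem}

\begin{proof}
An element $\gamma\in G_{k'}$ acts on $\CM_0$ by $\mathrm{diag}(\gamma_1,\gamma_2)\otimes1$, where
$\det\gamma_1=\det\gamma_2$. So $\gamma[a]\gamma^{-1}=[\gamma_2a\gamma_1^{-1}]$, and $\gamma$ commutes with
$e_1,\dots,e_{11}$. By (\ref{eq:MI}) we get $\gamma\CM_\theta=\CM_{\theta'}$, where
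$\theta'(a)=\theta(\gamma_2^{-1}a\gamma_1)$. Hence $\gamma x(\theta)=x(\theta')$. The map
$\theta\mapsto\theta'$ preserves the measure.
\end{proof}

\subsection{Counting charts}

\begin{prop}\label{prop:charts}
One can attach to each $\theta\in\Theta$ a chart $\phi_\theta$, locally constant in $\theta$, such that:
\begin{enumerate}
\item[(a)] $\phi_\theta$ covers $x(\theta)$ to depth $\ord\eta_\sigma$;
\item[(b)] the charts are indexed by a set of at most $cN^{33}$ labels;
\item[(c)] the set of $\theta$ with a given label and a given point $x(\theta)$ has measure at most
$cN^{-34}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $w_1=e_0+\theta(1)$ and $w_1'=(e_0-\theta(1))/4$. These are isotropic vectors of
$E_0\otimes_O\Z_\ell$ with $w_1w_1'+w_1'w_1=1$. Both are orthogonal to
\[ I'_\theta=\{[a]+\theta(a):a\in\mathfrak{sl}(\sT)\}, \]
and $I_\theta=\Z_\ell w_1\oplus I'_\theta$. So in Section \ref{ss:isotropic} we may use $w_1,w'_1$ as the
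first pair, and a basis of $I'_\theta$ as $w_2,w_3,w_4$.

The operator $\mu_1$ acts through the factor $P_0\otimes_O\Q_\ell$, where it is an isometry commuting with
$J$. Let $P_\theta\subset P_0\otimes K$ and $E_\theta\subset E_0\otimes K$ be the $O$-lattices which equal
$\mu_1P_0$ and $\mu_1E_0\mu_1^{-1}$ at $\fl$, and $P_0$ and $E_0$ at the other primes. Then
$\mu_1\CM_0=\sT\otimes_OP_\theta$, and
\begin{equation}\label{eq:three}
\CM_\theta=(\sT\otimes_OP_\theta)(I'_\theta).
\end{equation}
Here $I'_\theta$ is regarded as a totally isotropic direct summand, of rank $3$, of
\[ \mu_1W\mu_1^{-1}=(E_\theta\otimes_O\Z_\ell)\oplus(\mathfrak{sl}(\sT)\otimes J). \]

The triples $(P_\theta,E_\theta,J)$, with $E_\theta$ viewed inside $\End(P_\theta)$, fall into a bounded
number of isomorphism classes. Indeed, $P_\theta$ and $E_\theta$ are totally positive unimodular lattices of
fixed rank, so they lie in finitely many isometry classes. In particular $E_\theta$ is generated by elements
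$w$ for which $w^2$ lies in a fixed finite set. These, and $J$, are endomorphisms of $P_\theta$ of bounded
norm at every real place, and such endomorphisms are finite in number.

Fix a representative $(P,E,J_P)$ of each class. For each $\theta$ choose an isomorphism $u_\theta$ from its
representative to $(P_\theta,E_\theta,J)$, depending only on the latter triple. The lattice
$\CM=u_\theta^{-1}\CM_\theta$ lies in $V_\fl(A(q_1)\otimes_OP)$, and $u_\theta$ induces an isomorphism
\begin{equation}\label{eq:centre}
(A(q_1)\otimes_OP)_\CM\ \cong\ (A(q_1)\otimes_OP_\theta)_{\CM_\theta}=A(Q_0)_{\CM_\theta}.
\end{equation}
The {\it label} of $\theta$ consists of the representative, the lattice $\CM$, and the level structure
induced on the left side of (\ref{eq:centre}). By (\ref{eq:three}) and Lemma \ref{lem:MI}(b) there are at
most $cN^{33}$ labels.

Let $\phi_\theta$ be the chart centred at the left side of (\ref{eq:centre}). It depends only on the label.
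By (\ref{eq:transport}) we have $x(\theta)=\phi_\theta(z_\theta)$, where
\[ z_{\theta,\iota}(x,y)=\eta_\iota\,\iota\langle u_\theta^{-1}\Pi u_\theta\,x,y\rangle . \]
All the lattices involved agree at the primes above $p$. So $\ord z_{\theta,\iota}\ge\ord\eta_\iota$, which
proves (a).

For (c) we note that $P_0$ can be recovered from $P_\theta$ and $e_0$. The involution $e_0=w_1/2+2w'_1$
exchanges $\pi_1P_0$ and $(1-\pi_1)P_0$ at $\fl$. Hence
\begin{equation}\label{eq:recover}
P_\theta+e_0P_\theta=\varpi^{-1}P_0\qquad\text{at }\fl .
\end{equation}
Suppose that $\theta$ and $\theta'$ have the same label and give the same point. Since charts are injective,
$z_\theta=z_{\theta'}$. Since some $\eta_\iota$ is non-zero, the isometry $u=u_{\theta'}u_\theta^{-1}$ of
$P_0\otimes K$ commutes with $\Pi$. It also commutes with $J$, and therefore with $e_0$. It maps $P_\theta$
onto $P_{\theta'}$, so by (\ref{eq:recover}) it belongs to the finite group of isometries of $P_0$. Finally
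$\CM_{\theta'}=u\CM_\theta$. Thus $\theta'$ lies in a bounded number of classes modulo $N$.
\end{proof}

Different lattices may give the same point of $Y$. The next statement removes this multiplicity.

\begin{cor}\label{cor:set}
There is a non-empty $G_{k'}$-stable set $\Sigma$ of points $x(\theta)$, contained in one of the open sets
$U$, which is covered to depth $\ord\eta_\sigma$ by at most $cN^{-1/3}|\Sigma|$ charts.
\end{cor}

\begin{proof}
There are at most $N^c$ points. So those with $m(x)\ge\frac12N^{-c}$ have total mass at least $\frac12$. Sort
them by the dyadic interval containing $m(x)$, and by the first open set $U$ containing $x$. By Lemma
\ref{lem:galois} each class is Galois stable. One class $\Sigma$ has total mass at least $1/(c\log N)$. Put
$s=|\Sigma|$. Then
\[ m(x)\ge\frac1{cs\log N}\qquad\text{for all }x\in\Sigma. \]

As long as some label has at least $N^{1/2}$ points $x(\theta)$ in $\Sigma$ which are not yet covered, select
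its chart. This selects at most $sN^{-1/2}$ charts. By Proposition \ref{prop:charts}, the remaining points of
$\Sigma$ have total mass at most
\[ cN^{33}\cdot N^{1/2}\cdot cN^{-34}\le cN^{-1/2}. \]
So their number is at most $csN^{-1/2}\log N$. We select one more chart for each of them.
\end{proof}

\section{The isogeny estimate}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:norm}, and let $\Sigma$ be the set given by Corollary \ref{cor:set}. In the notation of
Proposition \ref{prop:det}, and using (\ref{eq:height}), we have
\[ D\le H^c,\qquad s\le N^c,\qquad h\le c(H+\log N),\qquad s/b\ge c^{-1}N^{1/3}. \]
Hence $R\le H^c\log N$. As $H\ge2$, the inequality $s\ge bR^d$ holds whenever $N\ge H^{c_2}$, for a suitable
constant $c_2$. Take the least power $N$ of $\ell^2$ with this property. Proposition \ref{prop:det} gives
\[ \ord\eta_\sigma\le R(2s)^{c_0}\le H^c. \]
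We conclude by Lemma \ref{lem:norm}(c).
\end{proof}

Let $\lambda$ be the prime of $K$ induced by $\sigma$. After a choice of bases, $T_\lambda A$ is an extension of
$O_\lambda$ by $O_\lambda(1)$ over $k_v$. Its Kummer class $\xi\in k_v^\times\widehat\otimes O_\lambda$ is given by
the period pairing. Put $o=\ord\otimes\,\sigma$ and $l=\log\otimes\,\sigma$. Then
\begin{equation}\label{eq:kummer}\CL_\sigma(A)=l(\xi)/o(\xi).\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:torsion}]
Choose $\sigma$ inducing $\lambda$, and let $\xi_1,\xi_2$ be the two Kummer classes. The values of $o$ and $l$ have
valuation at least $-c\log H$. The bound (\ref{eq:delta}) gives $\ord o(\xi_i)\le c\log H$.

Let $w\le2H$ be the number of $p$-power roots of unity in $k_v$. It kills every equivariant map
$(O/\lambda^m)(1)\to O/\lambda^m$. So $w$ times the given isomorphism respects the two extensions. It acts on the
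submodules and on the quotients by elements $a,b\in O_\lambda$ such that
\[ a\xi_1\equiv b\xi_2,\qquad ab\equiv w^2\cdot(\text{unit})\pmod{\lambda^m}. \]
For large $m$ the second congruence gives $\ord\sigma(a)\le c\log H$. Apply the functional $o(\xi_2)l-l(\xi_2)o$,
which kills $\xi_2$, to the first. By (\ref{eq:kummer}) we get
\[ \ord\bigl(\CL_\sigma(A_1)-\CL_\sigma(A_2)\bigr)\ge m/g-c\log H . \]
This exceeds $H^\kappa$ if $\kappa'$ is large, and Theorem \ref{thm:main} applies.
\end{proof}

\section{Hilbert modular forms}\label{sec:hilbert}

\subsection{Parallel weight two}

Let $f$ be as in the introduction. Its Hecke field $K$ is totally real. Since $f$ is Steinberg at $\fp$, it occurs in
the Jacobian of a Shimura curve. This gives an abelian variety $A_f/F$ of dimension $[K:\Q]$, which we choose in its
isogeny class so that $O$ acts. By Carayol's theorem \cite{Car} it has split toric reduction at $\fp$. The
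representation $\rho_{f,\sigma}$ is the $\sigma$-component of $V_pA_f$. At $\fp$ it is a Kummer extension, and the
$\tau$-component of its Fontaine--Mazur invariant is the ratio (\ref{eq:kummer}) for the variety $A_f^\tau$. Thus,
with the sign for which a Tate curve has invariant $\log q/\ord q$,
\[ \CL_\tau(f)=\CL_\sigma(A_f^\tau). \]
Under the hypotheses of \cite{Xie} this is also the Teitelbaum type invariant.

Let $K'\subset\Qb$ be the Galois closure of $\sigma(K)$, with ring of integers $O'$. For $\gamma\in G_{\Q_p}$ put
\[ A(\gamma)=A_f^{\gamma\tau}\otimes_{O,\gamma\sigma}O'. \]
It is defined over the Galois closure of $F$, and its height is at most $c\max(1,h(A_f))$. Its $L$-invariant at the
inclusion $K'\subset\Qb$ is $\gamma(\CL_\tau(f))$. We call $\gamma$ a {\it symmetry} if $A(\gamma)$ and $A(1)$ are
$K'$-linearly isogenous over $\Qb$. If $\gamma$ is not a symmetry, Theorem \ref{thm:main} gives
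\begin{equation}\label{eq:conj}
\ord\bigl(\gamma(\CL_\tau(f))-\CL_\tau(f)\bigr)\le\max\{p,h(A_f)\}^{\kappa''}.
\end{equation}

\begin{lem}\label{lem:sym}
Let $\gamma$ be a symmetry. Then $A_f^{\gamma\tau}$ is isogenous to $A_f^\tau$ over $\Qb$. If moreover
$\gamma\tau=\tau$, then $\gamma$ fixes all values of $(\Tr\rho_{f,\sigma})^2$.
\end{lem}

\begin{proof}
The first assertion holds because $A(\gamma)$ is isogenous to a power of $A_f^{\gamma\tau}$. If $\gamma\tau=\tau$, the
isogeny identifies $\rho_{f,\gamma\sigma}$ and $\rho_{f,\sigma}$ on an open normal subgroup of $G_F$. They are
absolutely irreducible on this subgroup, by (\ref{eq:end}) and Faltings' theorem. So they differ by a character. They
have the same determinant, so the square of this character is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
We show that some $\gamma\in G_{\Q_p}$ is not a symmetry. Under (b) this follows at once from Lemma \ref{lem:sym}.
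Under (a), suppose that every $\gamma$ is a symmetry. Then the stabilizer in $G_\Q$ of the geometric isogeny class of
$A_f^\tau$ contains both $G_{\tau(F)}$ and $G_{\Q_p}$. So it contains the Galois group of $\tau(F)\cap\Q_p=F\cap\Q_p$,
contrary to (a).

For $a\in\Q_p$ we have $\ord(\CL_\tau(f)-a)\le\ord(\gamma(\CL_\tau(f))-\CL_\tau(f))$. Now use (\ref{eq:conj}).
\end{proof}

\subsection{Hida families}

Suppose that $F$ has a second prime $\fp'$ above $p$. Consider a Hida family \cite{Hi1} of forms with trivial central
character which are new at $\fp$, with $U_\fp=1$, and nearly ordinary at $\fp'$. The weights at $\fp'$ vary, and the
other weights are equal to $2$. Let $\mathbb I$ be its coefficient domain, enlarged so that
$\tau(F_\fp)\subset\mathbb I[1/p]$. We use two standard properties.

$\bullet$ The Galois representation over $\mathrm{Frac}\,\mathbb I$ is a Kummer extension at $\fp$. So
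(\ref{eq:kummer}) defines an element $\CL_\tau(\mathbb I)\in\mathrm{Frac}\,\mathbb I$. It specializes to $\CL_\tau(f)$ at
the classical points $f$ outside a proper closed subset.

$\bullet$ At a point of parallel weight two, inertia at $\fp'$ acts with diagonal characters $\chi\varepsilon^{-1}$ and
$\varepsilon$, where $\chi$ is cyclotomic and $\varepsilon$ has finite order. The points where this order exceeds any given
bound are Zariski dense.

\begin{cor}\label{cor:hida}
The element $\CL_\tau(\mathbb I)$ is transcendental over $\Q_p$. In particular, if $\fp$ has degree one, then Conjecture
\ref{conj} holds at all classical points of the family, of any weight, outside a proper closed subset.
\end{cor}

\begin{proof}
Otherwise all specializations of $\CL_\tau(\mathbb I)$ lie in one finite Galois extension $E$ of $\Q_p$, which we may take
to contain $\tau(F_\fp)$. Let $f$ be a point of parallel weight two outside the exceptional closed subset. By
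(\ref{eq:conj}), every $\gamma\in G_E$ is a symmetry. By Lemma \ref{lem:sym}, the function
$(\chi\varepsilon^{-1}+\varepsilon)^2$ takes its values in $E$. So each value of $\varepsilon^2$ lies in an extension of $E$
of degree at most two. This bounds the order of $\varepsilon$, and contradicts the second property.
\end{proof}

\end{document}
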